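# Action gaps and almost quadratic growth of periodic orbits on symplectically aspherical manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let φ be a Hamiltonian diffeomorphism of a closed symplectically aspherical manifold. Ginzburg and Gürel proved that, if its fixed points are isolated, an action–index gap of φ^k stays bounded along a quasi-arithmetic sequence of iterations. We obtain non-zero action gaps bounded by the spectral norm of φ. When the periodic points are isolated, such gaps occur for every large k, and linearly many occur when k is a fixed integer times a large prime. As a consequence, every Hamiltonian diffeomorphism has at least κN²/log N periodic orbits of period at most N, for some κ>0 and all large N. The previous general bound had order N/log N. The main new fact is that φ acts trivially on the filtered Floer homology of φ^k after an action shift that does not depend on k.

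## 1. Introduction

Let (M,ω) be a closed connected symplectic manifold of dimension 2n>0 on which ω and c₁ vanish on π₂(M). Let φ be the time-one map of a smooth one-periodic Hamiltonian H with zero mean. We use the conventions of [GG10].

Let 𝒫_k ⊂ Fix(φ^k) be the set of points whose k-periodic trajectory is contractible. Let A_k and Δ_k be the action and the mean index on 𝒫_k, and put S_k = A_k(𝒫_k). Let Π(N) ≤ ∞ be the number of periodic orbits of φ of minimal period at most N. An orbit of period ℓ counts once, not ℓ times.

### Previous results

*Action gaps.* Suppose Fix(φ) is finite. Theorem 1.7 of [GG10] gives a fixed point x, a quasi-arithmetic sequence of iterations k, and points y_k ∈ 𝒫_k such that

$$0<|A_k(x)-A_k(y_k)|+|\Delta_k(x)-\Delta_k(y_k)|\le \mathrm{const}.$$

The authors point out that the action gap itself may be zero. The theorem was extended to other manifolds in [GG09, Theorem 1.4]. On aspherical manifolds, bounded non-zero action gaps were known for maps with displaceable support and for maps with a symplectically degenerate maximum; see [GG10].

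*Growth.* The gap theorem implies the Conley conjecture, which was proved in this setting by Ginzburg [Gi] after [SZe, FH, Hi]. Every large prime is a minimal period, so Π(N) is at least of order N/log N [GG15, §2.2]. Counting *points* instead of orbits, this gives N²/log N. Bai, Shelukhin, Wilkins and Xu [BSWX] recently obtained this bound on points for maps of arbitrary closed symplectic manifolds that have a symplectically degenerate maximum.

Stronger bounds are known on surfaces [LC]. In higher dimensions I know of no better order of growth for general φ. See [A+] for conjectures and questions on quadratic growth.

*The Smith inequality.* Shelukhin [Sh] produces periodic points by combining a Smith inequality with a bound on the lengths of all finite bars of φ^k. No such bound holds on aspherical manifolds, where bars can have length of order k. Accordingly, the growth estimate of Shelukhin and Zhao [SZh, Corollary 1.3] involves the spectral norm of the iterate, and gives no growth when that norm grows linearly.

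Using the Smith inequality, Alizadeh, Cristofaro-Gardiner, Pirnapasov and Shelukhin [ACPS] showed that the closure of the mean action spectrum contains an interval for every area-preserving disk map that is neither periodic nor a pseudo-rotation.

### New results

Let γ = γ(φ) be the spectral norm, recalled in §2.2. It satisfies

$$\gamma\le\|H\|:=\int_0^1(\max H_t-\min H_t)\,dt.$$

A **short pair** in 𝒫_k is a pair (z₋,z₊) with

$$0<A_k(z_+)-A_k(z_-)\le\gamma,\qquad |\Delta_k(z_+)-\Delta_k(z_-)|\le 2n+1 .$$

It **straddles** t if A_k(z₋)<t<A_k(z₊).

A point y ∈ 𝒫_k is **non-fixed** if φ(y)≠y. It is **visible** if it is isolated and its local Floer homology HF_*(φ^k,y;ℚ) is non-zero. For example, non-degenerate points are visible.

**Theorem A (non-zero action gaps).**

(a) *Every visible non-fixed point of 𝒫_k belongs to a short pair in 𝒫_k.*

(b) *Suppose Fix(φ) is finite. Then for every sufficiently large k, either 𝒫_k is infinite, or it contains a visible non-fixed point and hence a short pair.*

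(c) *Suppose Fix(φ) is finite. Then 𝒫_k contains a short pair for infinitely many k.*

**Theorem B (linearly many gaps).** *Let y ∈ 𝒫_d be visible and non-fixed. There is a bounded component I of ℝ∖S_d such that, for all but finitely many primes p, every t ∈ pI∖S_{dp} is straddled by a short pair in 𝒫_{dp}.*

*For these p, the set 𝒫_{dp} contains at least p|I|/γ − 1 orbits with pairwise distinct actions and with minimal period divisible by p.*

**Theorem C (growth).** *For every Hamiltonian diffeomorphism φ of M there is κ>0 such that, for all large N,*

$$\Pi(N)\ \ge\ \kappa\,\frac{N^2}{\log N},$$

*and φ has at least κN³/log N periodic points of period at most N.*

*If every Fix(φ^k) is finite, then the closure of the mean action spectrum ⋃_k S_k/k contains an interval.*

The growth bound requires no non-degeneracy or isolation hypothesis. Under an explicit generic condition, the logarithm disappears along a subsequence.

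**Theorem D.** *Suppose that some non-fixed y ∈ 𝒫_d is a non-degenerate fixed point of φ^d, and that no point of 𝒫_d outside the orbit of y has the same action. Then*

$$\limsup_{N\to\infty}\Pi(N)/N^2>0 .$$

*The Hamiltonians for which such d and y exist form a C^∞-open and dense set.*

Unlike in [GG10], our pairs need not contain a fixed point of φ. I do not know whether the alternative "𝒫_k is infinite" can be dropped from the short-pair conclusion of Theorem A(b), or whether the logarithm can be dropped from Theorem C.

### The idea

The map φ acts on the filtered Floer homology of φ^k by an operator T. This is the loop rotation operator, whose eigenspaces were studied by Polterovich and Shelukhin [PS]. We show that T−1 vanishes after any action shift larger than γ(φ), for all k at once. So the part of the barcode on which T is not unipotent has only short bars, however long the other bars are.

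A visible non-fixed point makes this part non-zero. The Seidel–Shelukhin–Zhao isomorphism then carries it from period d and action a to period dp and action pa. This lets us apply the strategy of [Sh, ACPS] to one summand of the barcode.

## 2. Background

### 2.1. Filtered and local Floer homology

Let G be the universal cover of Ham(M,ω). Its elements are generated by Hamiltonians with zero mean. We use the same letter for an element and its time-one map, so that φ ∈ G. For g ∈ G, let 𝒫(g) be the set of contractible fixed points. Its action spectrum S(g) is compact and nowhere dense.

For non-degenerate g, the Floer complex CF(g,J) is generated over ℤ by 𝒫(g) and graded by the Conley–Zehnder index. Its differential counts maps u: ℝ²→M satisfying

$$\partial_su+J_t(u)\partial_tu=0,\qquad g(u(s,t+1))=u(s,t),\qquad J_{t+1}=g^*J_t. \tag{1}$$

Continuation maps between two choices of J count solutions of (1) in which J also depends on s. In both cases the energy of a solution equals the drop in action.

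Write V^a(g) for the homology in action less than a, and V^{(a,b)}(g) for the homology in the window (a,b). Write ι for the maps V^a→V^b. Coefficients lie in a field 𝔽, shown when it matters. For degenerate g, these groups are defined by small perturbation at levels outside S(g), and V^a is extended to all a by a direct limit from below.

We use the following standard facts; see [SZe, GG10, PS].

**(F1)** For non-degenerate g, the persistence module V_m(g) has a finite barcode. A finite bar begins at the action of a point of index m and ends at the action of a point of index m+1.

**(F2)** The Conley–Zehnder index differs from the mean index by at most n. If g_j→g through C^∞-convergent Hamiltonians and z_j ∈ 𝒫(g_j), then a subsequence of z_j converges to a point of 𝒫(g), and the actions and mean indices converge.

**(F3)** If HF_m(g,y)≠0, then |m−Δ(y)| ≤ n. If 𝒫(g) is finite and V_m^{(a,b)}(g)≠0, then HF_m(g,y)≠0 for some y with action in (a,b).

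### 2.2. Products and conjugation

There are pair-of-pants products and conjugation isomorphisms

$$*:V^a_i(g)\otimes V^b_l(h)\to V^{a+b}_{i+l-n}(gh),\qquad C_f:V^a_i(g)\to V^a_i(fgf^{-1}).$$

Both are compatible with ι. The map C_f pushes points, solutions of (1), and J forward by f. The following properties hold.

**(P1)** The product is associative. The PSS isomorphisms V^∞_*(g) ≅ H_{*+n}(M) take it to the intersection product and take C_f to the identity.

**(P2)** For δ>0, the map V^δ(id)→V^∞(id) is an isomorphism. The class 1_δ ∈ V^δ_n(id) corresponding to [M] satisfies 1_δ∗x = x∗1_δ = ιx.

**(P3)** We have C_fC_h = C_{fh}, and C_g is the identity on V^a(g).

**(P4)** For x ∈ V_i^a(g) and w ∈ V_l^b(h),

$$x*w=(-1)^{(i-n)(l-n)}\,C_g(w)*x .$$

For these identities see [Se08, §2]. For the filtered product, unit and conjugation see [Sc, KS, PS].

Here is why the identities hold at the stated action levels. The operations count holomorphic sections of flat Hamiltonian fibrations over punctured spheres. For such a section, the energy is the total input action minus the output action. The identities are proved by gluing and by varying the complex structure of the base and the fibrewise almost complex structures. The connection stays flat throughout. Perturbations needed for transversality can be arbitrarily small, and are absorbed by the strict action inequalities.

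In particular, (P4) describes one flat fibration over a disk with two holes in two ways. A half twist changes the system of paths to the holes, replacing the holonomies (g,h) by (ghg⁻¹,g). It changes the identification of the h-end by g.

Put c(f) = inf{a : [M] ∈ im(V^a(f)→V^∞(f))} and γ_𝔽(f) = c(f)+c(f⁻¹). By [Sc], γ_𝔽 is non-negative, and it is positive if the time-one map is not the identity. It is bounded by the norm ‖·‖ of a generating Hamiltonian and is 1-Lipschitz in that norm. We set

$$\gamma(f)=\sup_{\mathbb F}\gamma_{\mathbb F}(f),$$

which has the same properties.

### 2.3. Iterations of an isolated fixed point

Let x ∈ 𝒫(g) be isolated. An integer m≥1 is *admissible* if λ^m≠1 for all eigenvalues λ≠1 of dg_x.

The point x is a *symplectically degenerate maximum* (SDM) if Δ(x)=0 and HF_n(g,x)≠0. This notion does not depend on the field. Indeed, such a point is strongly degenerate, and the homological condition then says that a generating function has a strict local maximum [GG10, Example 3.2 and §4.3].

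**(I1)** [GG10, Theorem 1.1 and the remark following Proposition 5.3.] For admissible m, the point x is isolated for g^m, and HF_*(g^m,x;𝔽₂) ≅ HF_*(g,x;𝔽₂) up to a shift of degree. Moreover, x is an SDM of g^m if and only if it is an SDM of g.

**(I2)** [GG09, Theorem 1.17], following [Hi, Gi]. Let x be an SDM of g with action c. For every small ε>0 and all sufficiently large m, there is δ_m ∈ (0,ε) with

$$V_{n+1}^{(mc+\delta_m,\;mc+\varepsilon)}(g^m)\ne0 .$$

We use (I2) over ℚ and over 𝔽₂. The grading in [GG09] exceeds ours by n.

### 2.4. Perturbations

Fix Hamiltonians H_j→H in C^∞, with zero mean, whose time-one maps φ_j have all positive iterates non-degenerate. These exist by the symplectic Kupka–Smale theorem. We have γ(φ_j)→γ.

On the Floer groups of φ_j^k we write **T = C_{φ_j}**. At chain level, T is push-forward by φ_j followed by continuation from (φ_j)_*J to J. It is defined over ℤ and preserves degree and filtration. Continuation solutions of zero energy are constant, so on generators

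$$T x=\pm\varphi_j(x)+(\text{terms of strictly smaller action}). \tag{2}$$

## 3. The uniform estimate

**Proposition 3.1.** *Let f,g ∈ G commute and let δ>γ(f). Then for every a,*

$$\iota\circ(C_f-1)=0:\ V^a(g)\to V^{a+\delta}(g).$$

**Proof.** Write δ=α+β with α>c(f) and β>c(f⁻¹). Choose ξ ∈ V_n^α(f) and η ∈ V_n^β(f⁻¹) that map to [M].

Since f and g commute, η′=C_g(η) also lies in V_n^β(f⁻¹). By (P1) it also maps to [M]. Hence ξ∗η and ξ∗η′ are classes in V^δ(id) that map to [M]. By (P2),

$$\xi*\eta=\xi*\eta'=1_\delta .$$

Let x ∈ V^a(g). We compute ξ∗x∗η in two ways using (P4). No signs occur, because ξ and η have degree n:

$$(\xi*x)*\eta=C_f(x)*\xi*\eta=\iota\, C_f(x),$$

$$\xi*(x*\eta)=\xi*\eta'*x=\iota\, x .$$

The two results agree by associativity. ∎

The shift δ does not depend on g. We apply this with f=φ_j and g=φ_j^k.

**Lemma 3.2.** *Let t ∉ S_k. Suppose that, over some field, T is not unipotent on V^t(φ_j^k) for infinitely many j. Then t is straddled by a short pair (z₋,z₊) in 𝒫_k.*

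*If the hypothesis holds in a fixed degree m, the pair can be chosen with*

$$|\Delta_k(z_-)-m|\le n,\qquad |\Delta_k(z_+)-(m+1)|\le n .$$

**Proof.** Fix such a j, large enough that t ∉ S(φ_j^k). Fix a degree m in which T is not unipotent. Let R be the number of generators of the Floer complex. Since T commutes with ι, the Fitting decomposition

$$V_m(\varphi_j^k)=\ker(T-1)^R\oplus W,\qquad W=\operatorname{im}(T-1)^R,$$

is a decomposition of persistence modules.

By Proposition 3.1, every bar of W has length at most γ(φ_j). By hypothesis W^t≠0, so one of these bars contains t. It is also a bar of V_m(φ_j^k). By (F1), its endpoints are the actions of two points of indices m and m+1.

Now let j→∞ and apply (F2). The limiting actions lie in S_k, so neither equals t. The limit points therefore form a short pair that straddles t, and they satisfy the stated index bounds. ∎

## 4. Two ways to detect non-unipotence

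### 4.1. A visible non-fixed point

**Lemma 4.1.** *Let y ∈ 𝒫_k be isolated, with action c and minimal period ℓ. Let a<c<b, with a,b ∉ S_k and b−a sufficiently small. Then for large j, over any field, V^{(a,b)}(φ_j^k) has a direct summand*

$$\bigoplus_{i\in\mathbb Z/\ell}E_i,\qquad E_0\cong HF_*(\varphi^k,y),\qquad T(E_i)=E_{i+1}.$$

**Proof.** Choose disjoint closed balls U_i centred at the points φ^i(y), containing no other fixed points of φ^k. Choose regular almost complex structures J^j for φ_j^k. Choose regular homotopies from (φ_j)_*J^j to J^j that are independent of s near and beyond s=±1. We may take all these data to converge in C^∞_loc as j→∞.

We claim that there is ε>0 such that, for large j, every Floer or continuation solution u of energy less than ε satisfies

$$u(s,0)\notin\bigcup_i\partial U_i\quad\text{for all }s.$$

Otherwise, along a subsequence, there are solutions u_j with energy tending to zero and with u_j(s_j,0) ∈ ∂U_i. There is no bubbling. A subsequence of u_j(·+s_j,·) therefore converges in C^∞_loc to a constant map. By the periodicity condition in (1), its value is a fixed point of φ^k on ∂U_i. This is impossible, which proves the claim.

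Take b−a<ε. By the claim, the window complex splits into subcomplexes K_i, generated by the points in U_i, and one further subcomplex generated by the remaining points. The continuation map respects this splitting.

For large j, all fixed points of φ_j^k in U_i are close to φ^i(y). They are contractible, have action in (a,b), and are sent into U_{i+1} by φ_j. Thus K_0 is the local Floer complex of y, and T maps E_i=H(K_i) isomorphically onto E_{i+1}. ∎

**Corollary 4.2.** *Suppose in addition that y is non-fixed and HF_m(φ^k,y;ℚ)≠0. Then, for every large j, T is not unipotent on at least one of*

$$V_m^b(\varphi_j^k;\mathbb Q),\qquad V_{m-1}^a(\varphi_j^k;\mathbb Q).$$

**Proof.** Since ℓ≥2, the operator T has trace zero on the degree m part of ⊕E_i. This is a non-zero rational vector space, so T is not unipotent on it. Now use the T-equivariant exact sequence V_m^b→V_m^{(a,b)}→V_{m−1}^a. ∎

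### 4.2. Passing to a prime iterate

**Proposition 4.3.** *Let p be an odd prime and let f,g ∈ G commute. Suppose that g and g^p are non-degenerate, that Fix(g)∩𝒫(g^p)=𝒫(g), and that pa ∉ S(g^p). If C_f is not unipotent on V^a(g;𝔽_p), then it is not unipotent on V^{pa}(g^p;𝔽_p).*

**Proof.** Both groups are unchanged when a moves slightly, so we may assume that a is generic. We pass to dual spaces, which does not affect unipotence.

*Step 1: the isomorphism.* The ℤ/p-equivariant Tate complex of g^p in this action range is

$$CF^{<pa}(g^p)^\vee\otimes\mathbb F_p((u))\langle\theta\rangle,\qquad \deg u=2,\quad\deg\theta=1 .$$

Its differential is the Floer differential plus terms that raise the total degree in u and θ. Let Ĥ be its cohomology. Shelukhin and Zhao [SZh, Theorem 1 and the corollary following it], extending Seidel [Se15], prove that

$$\Theta=P\circ F:\ V^a(g)^\vee\otimes\mathbb F_p((u))\langle\theta\rangle\longrightarrow\widehat H$$

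is an isomorphism. Here F is the algebraic map induced by x↦x^{⊗p}, and P is the equivariant product with p inputs.

*Step 2: naturality.* The construction uses auxiliary data D. These consist of almost complex structures for g, together with equivariant families, parametrized by S^∞, of almost complex structures for g^p and of perturbation data on the p-legged pants.

Two choices D and D′ are related by a continuation map κ for g and an equivariant continuation map κ̂ for g^p. The map κ̂ is the ordinary continuation map plus terms that raise the degree in u and θ. On cohomology,

$$\widehat\kappa\circ\Theta_D=\Theta_{D'}\circ(\kappa\otimes1). \tag{3}$$

This is the usual independence of auxiliary data (compare [Wi, Su]), and we recall the argument. By gluing, κ̂∘P_D and P_{D′}∘κ^{⊗p} are each chain homotopic to an equivariant product with the input data of D and the output data of D′. The two families of data on the pants are equivariantly homotopic relative to the ends. This is because ℤ/p acts freely on S^∞, and the spaces of compatible almost complex structures and of small inhomogeneous terms are contractible. A generic homotopy gives a chain homotopy between the two products.

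By the ℤ-grading, only a finite-dimensional part of S^∞ contributes. The inhomogeneous terms can therefore be kept uniformly small, so this chain homotopy respects the generic action level pa. Finally, F is natural for filtered chain maps. This proves (3).

Since f commutes with g, pushing D forward by f gives another choice of data f_*D for the same g and g^p. Composition with f identifies all the oriented moduli spaces for D with those for f_*D. Combine this identification with (3). We obtain an automorphism Ĉ_f of Ĥ that corresponds under Θ to C_f^∨⊗1. It is induced by a chain map whose leading term induces C_f^∨ on V^{pa}(g^p)^∨.

*Step 3: conclusion.* Filter the Tate complex by the degree in u and θ. In each total degree this filtration is finite. The first page of the spectral sequence is

$$V^{pa}(g^p)^\vee\otimes\mathbb F_p((u))\langle\theta\rangle ,$$

and Ĉ_f acts on it as C_f^∨⊗1. If C_f were unipotent on V^{pa}(g^p), then Ĉ_f would be unipotent on every page, and hence on Ĥ. By Step 2, C_f would then be unipotent on V^a(g). ∎

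## 5. Proof of Theorem A

### Part (a)

Put c=A_k(y) and choose m with HF_m(φ^k,y;ℚ)≠0. By (F3), |m−Δ_k(y)| ≤ n. Choose a<c<b as in Lemma 4.1. One of the two alternatives of Corollary 4.2 holds for infinitely many j.

In the first alternative, apply Lemma 3.2 at level b in degree m, and put z=z₊. In the second, apply it at level a in degree m−1, and put z=z₋. In both cases

$$0<|A_k(z)-c|\le\gamma+(b-a),\qquad |\Delta_k(z)-\Delta_k(y)|\le 2n+1 .$$

Since S_k is nowhere dense, we can let b−a→0. If one of the resulting points z satisfies |A_k(z)−c| ≤ γ, we are done. Otherwise, by compactness, they have a limit point z ∈ 𝒫_k with |A_k(z)−c|=γ>0 and the same index bound. In either case y and z form a short pair. ∎

### Part (b)

For x ∈ Fix(φ)∩𝒫_k, the numbers A_k(x)/k and Δ_k(x)/k depend only on x. So they range over finite sets that are independent of k.

Let k be large and suppose that 𝒫_k is finite. Since V_n^∞(φ^k;ℚ)≠0, (F3) gives x ∈ 𝒫_k with HF_n(φ^k,x;ℚ)≠0. If x is non-fixed, we are done.

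Suppose that φ(x)=x. By (F3), 0 ≤ Δ_k(x) ≤ 2n. For large k this forces Δ_k(x)=0, so x is an SDM of φ^k.

Let r be the least common multiple of:

- the order in π₁(M) of the one-periodic trajectory of x;
- the orders of those eigenvalues of dφ_x that are k-th roots of unity.

Then r divides k, x is an isolated point of 𝒫_r, and k/r is admissible for x as a fixed point of φ^r. By (I1), x is an SDM of φ^r.

Only finitely many pairs (x,r) arise as k varies. So we can use one ε and one threshold in (I2) for all of them. For large k, (I2) over ℚ and (F3) give a visible y ∈ 𝒫_k with

$$0<\frac{A_k(y)}k-\frac{A_k(x)}k<\frac\varepsilon k .$$

For large k, this difference is smaller than any positive difference between mean actions of fixed points of φ. Hence y is non-fixed. ∎

### Part (c)

We work over 𝔽₂. Choose x ∈ 𝒫_1 with HF_n(φ,x)≠0. By (F3), Δ_1(x)≥0.

Suppose first that Δ_1(x)=0. Apply (I2) with ε<γ, and then (F2). For every large k this gives z ∈ 𝒫_k with

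$$0<A_k(z)-A_k(x)\le\varepsilon,\qquad 1\le\Delta_k(z)\le2n+1 .$$

Thus (x,z) is a short pair.

Now suppose that Δ_1(x)>0. For r>n put

$$\beta_r(g)=\inf\{\delta>0:\ \iota:V_r^a(g)\to V_r^{a+\delta}(g)\text{ vanishes for all }a\}.$$

For non-degenerate g this is the length of the longest bar in degree r. It is finite because V_r^∞(g)=0.

With ξ and η as in the proof of Proposition 3.1, the shift map on V_r(fg) is w↦ξ∗(η∗w). It therefore factors through V_r(g), and

$$\beta_r(fg)\le\beta_r(g)+\gamma(f). \tag{4}$$

In particular, β_r(φ_j^k)→β_r(φ^k) for each k. Also β_r(id)=0.

By (I1) and (F3), for every admissible k there is m ≥ kΔ_1(x)−n with HF_m(φ^k,x)≠0. Lemma 4.1 and the exact sequence give levels a,b ∉ S_k such that V_m^b(φ^k) or V_{m−1}^a(φ^k) is non-zero. These groups are locally constant at such levels. Hence, for arbitrarily large r, there is k with β_r(φ^k)>0.

For such r, let k(r) be the least such k. By (4),

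$$0<\beta_r(\varphi^{k(r)})\le\gamma .$$

By (F1) and (F2), the endpoints of the longest bars of V_r(φ_j^{k(r)}) yield a short pair in 𝒫_{k(r)} with mean indices at least r−n. Each function Δ_k is bounded on 𝒫_k, so k(r)→∞ as r→∞. ∎

## 6. Proofs of Theorems B and C

We first deal with torsion in π₁(M). By compactness, the d-periodic trajectories of H lie in finitely many free homotopy classes. For large j, those of H_j lie in the same classes. Let q be the least common multiple of the finite orders among these classes. If m is coprime to q, then

$$\operatorname{Fix}(\varphi^d)\cap\mathcal P_{dm}=\mathcal P_d, \tag{5}$$

and the same holds for φ_j when j is large.

### Proof of Theorem B

By Corollary 4.2, after passing to a subsequence, there is t₀ ∉ S_d such that T is not unipotent on V^{t₀}(φ_j^d;ℚ) for any j. Let I be the component of ℝ∖S_d that contains t₀.

Let p be a prime not dividing 2dq, and let t ∈ pI∖S_{dp}. By (F2), for large j we have t ∉ S(φ_j^{dp}), and S(φ_j^d) misses the segment between t₀ and t/p. Hence T is not unipotent on V^{t/p}(φ_j^d;ℚ).

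We now reduce modulo p. Let L be V^{t/p}(φ_j^d;ℤ) modulo torsion. By (P3), T^d=1 on L. So the characteristic polynomial of T on L has a cyclotomic factor Φ_r with r>1 and r dividing d. Since Φ_r(1) divides r, it is non-zero modulo p. Thus T is not unipotent on L/pL. By the universal coefficient theorem, L/pL is a T-equivariant subquotient of V^{t/p}(φ_j^d;𝔽_p). So T is not unipotent on that group either.

Apply Proposition 4.3 with f=φ_j and g=φ_j^d, using (5). It shows that T is not unipotent on V^t(φ_j^{dp};𝔽_p) for large j. By Lemma 3.2, t is straddled by a short pair in 𝒫_{dp}.

It follows that every component of pI∖S_{dp} has length at most γ. Since S_{dp} is compact, I is bounded, and

$$\#(S_{dp}\cap pI)\ \ge\ p|I|/\gamma-1 .$$

The action is constant along orbits of φ, so distinct values come from distinct orbits.

Finally, let z ∈ 𝒫_{dp} have action in pI. If φ^d(z)=z, then (5) gives A_{dp}(z) ∈ pS_d, which is disjoint from pI. So the minimal period of z divides dp but does not divide d. It is therefore divisible by p. ∎

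### Proof of Theorem C

If some Fix(φ^k) is infinite, then Π(N)=∞ for N≥k and there is nothing to prove. Otherwise Theorem A(b) provides a visible non-fixed point in some 𝒫_d, and Theorem B applies.

The orbits obtained from a prime p not dividing 2dq have minimal period pd′ with d′ dividing d. So different primes give different orbits. By the prime number theorem,

$$\Pi(N)\ \ge\sum_{\substack{p\le N/d\\ p\nmid 2dq}}\Big(\frac{p|I|}{\gamma}-1\Big)=\Big(\frac{|I|}{2\gamma d^2}+o(1)\Big)\frac{N^2}{\log N}.$$

Each orbit obtained from p has at least p points. The number of periodic points of period at most N is therefore at least

$$\Big(\frac{|I|}{3\gamma d^3}+o(1)\Big)\frac{N^3}{\log N}.$$

Lastly, S_{dp}/(dp) meets every subinterval of I/d of length greater than γ/(dp). Letting p→∞ shows that the closure of the mean action spectrum contains I/d. ∎

## 7. Proof of Theorem D

Here a trace computation replaces Proposition 4.3, so the iterate need not be prime. Traces of conjugation maps on unfiltered Floer homology were studied by Tonkonog [To].

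Let c=A_d(y), and let ℓ≥2 be the minimal period of y. The complement of the orbit of y in 𝒫_d is compact. So there is δ>0 such that this orbit is the only one in 𝒫_d with action in [c−δ,c+δ].

Let m be coprime to the integer q of §6. Choose

$$s\in(m(c-\delta),\,mc)\setminus S_{dm},\qquad t\in(mc,\,m(c+\delta))\setminus S_{dm}.$$

For large j, consider the rational Floer complex of φ_j^{dm} in the window (s,t). By (5) and the non-degeneracy of y, the generators fixed by φ_j^d form a single φ_j-orbit of ℓ points. These points all have the same index. In particular, no generator is fixed by φ_j.

By (2), T has no non-zero diagonal entries. The non-zero diagonal entries of T^d occur only on this orbit. There the leading part of T is a signed cyclic permutation matrix of size ℓ. Since ℓ divides d, its d-th power is plus or minus the identity. The supertraces are therefore

$$\operatorname{str}T=0,\qquad \operatorname{str}T^d=\pm\ell .$$

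The same values hold on homology. A unipotent operator has the same supertrace as all its powers, so T is not unipotent on V^{(s,t)}(φ_j^{dm};ℚ). By the exact sequence and Lemma 3.2, at least one of s and t is straddled by a short pair in 𝒫_{dm}.

This holds for all choices of s and t. So either every allowed s is straddled, or every allowed t is. In both cases

$$\#S_{dm}\ge m\delta/\gamma-1\qquad\text{for all }m\text{ coprime to }q. \tag{6}$$

We may assume that Π(N) is always finite. An orbit o of minimal period ℓ(o) lies in Fix(φ^k) for at most N/ℓ(o) values k≤N. Summing (6) over m≤N/d gives a constant κ>0 such that, for large N,

$$\kappa N\ \le\sum_{\ell(o)\le N}\frac1{\ell(o)}\ =\ \frac{\Pi(N)}N+\sum_{k<N}\frac{\Pi(k)}{k(k+1)} .$$

Hence limsup Π(N)/N² ≥ κ/2.

It remains to show that the hypothesis is open and dense. It is open because the orbit of y persists under perturbation, and by (F2) the other actions stay away from c.

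For density, start with a Hamiltonian all of whose iterates are non-degenerate. By Theorem A(b), it has a non-fixed point y in some 𝒫_d. Choose a function on S¹×M that equals 1 near the closed trajectory of y and vanishes near the finitely many other d-periodic trajectories. Adding a small multiple of this function to H does not change the d-periodic trajectories. It shifts the action of the orbit of y relative to all the others, so the hypothesis then holds. ∎
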